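\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[Eigenfunctions on strictly convex planar domains]{Sharp $L^p$ growth and scarring of Laplace eigenfunctions on every strictly convex planar domain}
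\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every smooth convex planar domain with positively curved boundary, a positive proportion of any orthonormal basis of Dirichlet or Neumann eigenfunctions satisfies $\norm{u_\lambda}_{L^\infty}\ge c\lambda^{1/12}$, and analogous bounds hold in $L^p$. The disk shows that these rates are optimal. We also prove that no such domain is quantum ergodic, and that on every domain close to the disk most eigenfunctions agree with explicit quasimodes to infinite order. No integrability or genericity is assumed. The main step uses the determinant method to show that almost all KAM quasi-eigenvalues are polynomially separated.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be a bounded convex domain whose boundary is $C^\infty$ and has positive curvature. We call such a domain \emph{strictly convex}. An \emph{eigenbasis} is any orthonormal basis $(u_j)_{j\ge1}$ of $L^2(\Omega)$, real or complex, such that
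\[
-\Delta u_j=\lambda_ju_j,\qquad \mathcal Bu_j=0,\qquad \lambda_1\le\lambda_2\le\cdots,
\]
where $\mathcal Bu=u|_{\partial\Omega}$ (Dirichlet) or $\mathcal Bu=\partial_\nu u|_{\partial\Omega}$ (Neumann). For $\lambda\ge2$ put
\[
\sigma_p(\lambda)=
\begin{cases}
1,&1\le p<4,\\[2pt]
(\log\lambda)^{1/4},&p=4,\\[2pt]
\lambda^{\frac1{12}-\frac1{3p}},&4<p\le\infty.
\end{cases}
\]
This is the $L^p$ norm, up to constants, of a typical eigenfunction of the disk. The first result says that at least this much growth occurs on every strictly convex domain.

\begin{theorem}\label{thm:growth}
Let $\Omega$ be strictly convex. There are constants $\delta>0$ and $c_p>0$ such that, for every eigenbasis and every $1\le p\le\infty$, the inequality
\[
\norm{u_j}_{L^p(\Omega)}\ge c_p\,\sigma_p(\lambda_j)
\]
holds for a set of indices $j$ of lower density at least $\delta$. In particular, a positive proportion of the eigenfunctions satisfy $\norm{u_j}_{L^\infty(\Omega)}\ge c\lambda_j^{1/12}$.
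\end{theorem}

\begin{remark*}
On the disk, Cheng \cite{Cheng} proved this inequality for $4<p\le\infty$ and all eigenfunctions, using separation of variables. His formulas, or Theorem \ref{thm:near} below, show that Theorem \ref{thm:growth} becomes false if $\sigma_p$ is replaced by any $\sigma$ with $\sigma/\sigma_p\to\infty$. The range $2\le p<4$ follows from H\"older's inequality. For a general strictly convex domain, we know of no earlier proof that $\norm{u_j}_{L^\infty}$ is even unbounded. We make no claim about all eigenfunctions, since those associated with chaotic parts of the billiard are expected to be much smaller.
\end{remark*}

\subsection{Detailed study of individual eigenfunctions}

The growth comes from concentration on caustics. A \emph{caustic} is a closed convex curve in $\Omega$ such that a billiard trajectory tangent to it remains tangent after each reflection. The unit vectors along its positively oriented tangent chords form a two-dimensional invariant torus in the three-dimensional phase space $\overline\Omega\times S^1$.

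\begin{definition*}
Extend $u_j$ by zero to $\R^2$. A measure $\mathfrak m$ on $\Omega\times\R^2$ is the \emph{semiclassical measure} of a subsequence if, along that subsequence,
\[
\big\langle a(x,\lambda_j^{-1/2}D)u_j,u_j\big\rangle\to\int a\,d\mathfrak m\qquad\text{for all }a\in C_c^\infty(\Omega\times\R^2).
\]
An eigenbasis is \emph{quantum ergodic} if some subsequence of density one has the normalized Liouville measure on $\Omega\times S^1$ as its semiclassical measure.
\end{definition*}

Lazutkin \cite{Laz73} proved that a strictly convex billiard is never ergodic. The next theorem is the quantum counterpart.

\begin{theorem}\label{thm:scar}
Let $\Omega$ be strictly convex. There are $\delta>0$ and $M<\infty$ such that every eigenbasis admits a set $\mathcal S\subset\mathbb N$ of lower density at least $\delta$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each semiclassical measure of a subsequence of $(u_j)_{j\in\mathcal S}$ gives mass at least $\delta$ to the invariant torus of a single caustic.
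\item For $j\in\mathcal S$, the multiplicity of $\lambda_j$ is at most $M$.
\end{enumerate}
In particular, no eigenbasis of a strictly convex planar domain is quantum ergodic.
\end{theorem}

Near the disk we can identify most eigenfunctions and obtain matching upper bounds. The quasimodes $v_{k,\omega}$ in the next statement are the superpositions of plane waves defined in \eqref{eq:v}. Each is attached to one caustic.

\begin{theorem}\label{thm:near}
For every $\eps>0$ there is a $C^\infty$ neighborhood of the unit disk such that, for every $\Omega$ in this neighborhood and every eigenbasis, there is a set $\mathcal S\subset\mathbb N$ of lower density at least $1-\eps$ on which
\[
\norm{u_j}_{L^p(\Omega)}\asymp\sigma_p(\lambda_j)\qquad\text{for all }1\le p\le\infty.
\]
Moreover, for $j\in\mathcal S$ the multiplicity of $\lambda_j$ is at most two, and there are a quasimode $v=v_{k,\omega}$ with $|k-\sqrt{\lambda_j}|\le1$ and numbers $a_1,a_2$ with $|a_1|+|a_2|\asymp1$ such that
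\[
\norm{u_j-a_1v-a_2\bar v}_{L^\infty(\Omega)}=O(\lambda_j^{-\infty}).
\]
\end{theorem}

Following Sarnak \cite{Sarnak} and Cheng \cite{Cheng}, write $E^p(\Omega)$ for the set of limit points of $\log\norm{u_\lambda}_{L^p}/\log\lambda$ over normalized eigenfunctions with $\lambda\to\infty$.

\begin{corollary}
Let $\Omega$ be strictly convex, with either boundary condition, and let $4\le p\le\infty$. Then $\sup E^p(\Omega)\ge\frac1{12}-\frac1{3p}$, and $\frac1{12}-\frac1{3p}\in E^p(\Omega)$ if $\Omega$ is close to the disk. The number of distinct eigenvalues in $[0,\Lambda]$ is $\asymp\Lambda$ as $\Lambda\to\infty$.
\end{corollary}

\begin{proof}
The assertions about $E^p$ follow from Theorems \ref{thm:growth} and \ref{thm:near}. The last one follows from Theorem \ref{thm:scar}(ii) and Weyl's law.
\end{proof}

\begin{remark*}
Convexity alone is not enough. The square has a uniformly bounded eigenbasis and only $O(\Lambda/\sqrt{\log\Lambda})$ distinct eigenvalues in $[0,\Lambda]$.
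\end{remark*}

\subsection{Related work}

Sharp $L^p$ upper bounds on surfaces with boundary are due to Smith and Sogge \cite{SS}. Polynomial lower bounds usually rest on symmetry, integrability or arithmetic. Toth and Zelditch \cite{TZ1,TZ2} studied which manifolds have uniformly bounded eigenfunctions, and proved growth of joint eigenfunctions in the quantum integrable case. The disk was treated by Lavoie and Poliquin \cite{LP} and then completely by Cheng \cite{Cheng}. A lower bound valid for every basis requires some control of multiplicities: round spheres of dimension at least three have uniformly bounded eigenbases \cite{HWZZ}.

Quasimodes attached to caustics go back to Keller and Rubinow \cite{KR}. Lazutkin constructed a family of positive density for strictly convex domains, see \cite{LazBook}. For general KAM systems see Colin de Verdi\`ere \cite{CdV} and Popov \cite{Popov}. As Arnold \cite{Arnold} pointed out, quasimodes need not be close to eigenfunctions, because eigenvalues may cluster. Zelditch \cite[Problem 5 and the discussion after it]{ZelSurvey} recorded the resulting problem of proving that KAM systems are not quantum ergodic, and that a positive proportion of true eigenfunctions localize on the tori. Gomes \cite{Gomes} proved the failure of quantum ergodicity, and Gomes and Hassell \cite{GH} proved scarring on tori in dimension two, for almost every member of suitable one-parameter families of Gevrey KAM Hamiltonians. As in the work of Hassell \cite{Hassell} and of Li and Zworski \cite{LZ} on ergodic billiards, clustering is excluded there by varying the parameter. This gives no information about a prescribed system.

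The new ingredient here is Theorem \ref{thm:sep}, which applies to a fixed domain. Of the $\asymp R^2$ quasi-eigenfrequencies in $[R,2R]$, all but $O(R^{11/6+\eps})$ lie at distance more than $R^{-N}$ from the others. Near-coincidences correspond to lattice points very close to smooth surfaces in $\R^3$. We place these points on algebraic surfaces by the determinant method of Bombieri and Pila \cite{BP,Pila}. Components of low degree are handled by an argument of Jarn\'ik's type \cite{Jarnik}, components of high degree by Salberger's theorem \cite{Salberger}, and lines by the centro-affine curvature of the action curve. The scheme is modeled on Heath-Brown's treatment of equal values of binary forms \cite{HB}.

The other ideas are known. Section \ref{sec:quasi} is a short derivation of Lazutkin's quasimodes in the form we need. The passage from windows containing boundedly many eigenvalues to scarring appears in \cite{ZelNote,Hassell,GH}. Comparisons between the number of quasimodes and Weyl's law appear in \cite{LazBook,GomesMush}.

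\subsection*{Notation and conventions}

We put $\T=\R/\Z$ and $k_j=\sqrt{\lambda_j}$. The outward normal is $\nu$, and $\xi^\perp$ is the rotation of $\xi$ by $\pi/2$. The lower density of $\mathcal S$ is $\liminf_{n}\#(\mathcal S\cap[1,n])/n$. Constants, including those in $O(\cdot)$ and in the two-sided comparison $\asymp$, may depend on $\Omega$, on a fixed family of caustics, and on $p$, $\eps$ and $N$. They never depend on the frequency parameters $k$ and $R$, which are assumed large. A quantity is $O(k^{-\infty})$ if it is $O(k^{-s})$ for every $s$.

\section{Properties of caustics}

\subsection{Basic identities}

Let $I\subset(0,1/2)$ be a compact interval. Let $X:\T\times I\to\partial\Omega$ be a smooth map such that each $X(\cdot,\omega)$ is a counterclockwise diffeomorphism. For functions of $(\theta,\omega)$ we usually suppress $\omega$, and a prime means $\partial_\theta$. Define $d(\theta)>0$ and the unit vector $\be(\theta)$ by
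\begin{equation}\label{eq:chord}
X(\theta+\omega)-X(\theta)=d(\theta)\be(\theta),
\end{equation}
and set
\[
r_+(\theta)=-\be^\perp(\theta)\cdot X'(\theta),\qquad r_-(\theta)=\be^\perp(\theta-\omega)\cdot X'(\theta),\qquad \varrho=\be^\perp\cdot\be'.
\]
Strict convexity gives $r_\pm>0$. Differentiating \eqref{eq:chord} gives $d(\theta)\varrho(\theta)=r_+(\theta)+r_-(\theta+\omega)$. Thus $\varrho>0$, and $\be$ makes one monotone turn as $\theta$ runs over $\T$. The point
\[
Y=X+\frac{r_+}{\varrho}\,\be
\]
lies in the interior of the chord and satisfies $\be^\perp\cdot Y'=0$. So $Y$ is the envelope of the chords. Finally let
\[
S(\theta)=\int_0^\theta\be\cdot X',\qquad L(\omega)=S(1),\qquad A(\omega)=\int_0^1d(\theta)\,d\theta-\omega L(\omega).
\]
We call $\gamma=\frac1{2\pi}(A,L):I\to\R^2$ the \emph{action curve}.

\begin{definition*}
A \emph{Diophantine set} is a compact subset of $\R$ of positive measure, without isolated points, on which $\dist(l\omega,\Z)\ge c\,l^{-2}$ for some $c>0$ and all integers $l\ge1$. A \emph{caustic family} is a map $X$ as above, with $\be\cdot Y'>0$ on $\T\times I$, together with a Diophantine set $\cC$ in the interior of $I$ such that the law of reflection
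\begin{equation}\label{eq:reflect}
\big(\be(\theta)-\be(\theta-\omega)\big)\cdot X'(\theta)=0
\end{equation}
holds for all $\theta\in\T$ and $\omega\in\cC$.
\end{definition*}

We call a smooth function on $\T\times I$ \emph{flat} if it vanishes on $\T\times\cC$. Since $\cC$ has no isolated points, all its derivatives vanish there too. A flat function is therefore $O(k^{-\infty})$ on the set where $\dist(\omega,\cC)\le k^{-1/2}$.

\begin{lemma}\label{lem:flat}
For a caustic family, the functions $r_+-r_-$ and $d(\theta-\omega)+S(\theta-\omega)-S(\theta)-A$ are flat.
\end{lemma}

\begin{proof}
Let $\omega\in\cC$. By \eqref{eq:reflect}, $r_+^2=r_-^2$, so $r_+=r_-$. The second function is periodic, and it has mean zero because $\int_0^1(S(\theta)-S(\theta-\omega))\,d\theta=\omega L$. Since $d'(\theta)=\be(\theta)\cdot(X'(\theta+\omega)-X'(\theta))$, its derivative is $(\be(\theta-\omega)-\be(\theta))\cdot X'(\theta)=0$.
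\end{proof}

\subsection{Nondegenerate action curves}

For a smooth curve $\gamma=(\gamma_1,\gamma_2):I\to\R^2$ put
\[
W=\det(\gamma,\partial_\omega\gamma),\qquad Z=\det(\partial_\omega\gamma,\partial_\omega^2\gamma),\qquad G=\partial_\omega\log|Z/W^3|,\qquad K=G^2\,\frac WZ,
\]
and
\[
\Phi(\omega,\omega_*)=\frac{\big(\gamma_1(\omega),\gamma_1(\omega_*),\gamma_2(\omega_*)\big)}{\gamma_2(\omega)}\in\R^3 .
\]
Up to a constant factor, $K$ is the square of the centro-affine curvature. It is unchanged by reparametrization and by invertible linear maps.

\begin{definition*}
The curve $\gamma$ is \emph{nondegenerate} if the following hold.
\begin{enumerate}[label=(N\arabic*)]
\item $\gamma_2>0$, and $W$, $Z$ and $\partial_\omega K$ have no zeros on $I$.
\item There are $J\ge1$ and $c>0$ such that every real polynomial $P$ on $\R^3$ of degree at most $8$ satisfies
\[
\max_{|\alpha|\le J}|\partial^\alpha(P\circ\Phi)|\ge c\norm P\quad\text{everywhere on }I^2,
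\]
where $\norm P$ is the norm of the vector of coefficients.
\end{enumerate}
\end{definition*}

Condition (N1) implies that $G$ has no zeros. Property (N2) is preserved by $C^J$-small perturbations of $\Phi$, and by invertible affine changes of variables in the source and target. It holds whenever $\Phi$ is real analytic and its image lies on no algebraic surface of degree at most $8$. Indeed, consider the set of pairs $(P,y)$ with $\norm P=1$ and $y\in I^2$ such that the $J$-jet of $P\circ\Phi$ vanishes at $y$. These compact sets decrease with $J$ and have empty intersection, so one of them is empty.

For a caustic family and a measurable set $\cC'\subset\cC$ we define
\[
\mu(\cC')=\frac{4\pi}{|\Omega|}\int_{\cC'}|W|\,d\omega .
\]

\subsection{Existence of nondegenerate families}

We use the KAM theorem with smooth dependence on the frequency, due to P\"oschel \cite{Poschel}. For the version for maps see \cite{Shang,LazBook}. The conjugacy below has been extended off the Diophantine set by Whitney's theorem.

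\begin{theorem}[KAM]\label{thm:kam}
Let $I_1$ be a compact interval in the interior of a compact interval $I_2$, and let $\mathcal D$ be a Diophantine set in the interior of $I_1$. Let $\rho$ be real analytic with positive derivative near $I_2$, and put $f_0(x,u)=(x+u,u)$. Given $s\ge1$ and $\eta>0$, there is a $C^\infty$ neighborhood of $f_0$ with the following property. If $f:\T\times I_2\to\T\times\R$ lies in it and $f^*(\rho(u)dx)-\rho(u)dx$ is exact, then there is a smooth map $U:\T\times I_1\to\T\times I_2$ such that
\[
\norm{U-\mathrm{id}}_{C^s}\le\eta,\qquad f\circ U=U\circ f_0\quad\text{on }\T\times\mathcal D .
\]
\end{theorem}

\begin{proposition}\label{prop:exist}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every strictly convex domain has a caustic family with nondegenerate action curve.
\item Given $\eps>0$, every domain in a $C^\infty$ neighborhood of the unit disk has such a family with $\mu(\cC)\ge1-\eps$.
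\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\vartheta$ be the angle between a trajectory and the boundary. Lazutkin's coordinates \cite{Laz73,LazBook} consist of a counterclockwise parametrization $x\mapsto\Gamma(x)$ of $\partial\Omega$ by $\T$ and a variable $y\ge0$ with $y^2=c|\Gamma'(x)|(1-\cos\vartheta)$. In them the billiard map is
\[
f(x,y)=\big(x+y+y^3f_1(x,y),\ y+y^4f_2(x,y)\big),
\]
with $f_1,f_2$ smooth up to $y=0$, and $f^*(y^2dx)-y^2dx$ is exact.

Let $q$ be a large integer and put $u=qy$. In the rest of (i), errors and limits as $q\to\infty$ are taken in $C^s$, where $s$ is fixed and as large as needed. For bounded $u$ we have $f=g\circ(\mathrm{id}+O(q^{-3}))$ with $g(x,u)=(x+u/q,u)$. The linear maps $g^j$ with $|j|\le q$ are uniformly bounded. Hence $g^{-q}\circ f^q$ is a composition of $q$ maps of the form $\mathrm{id}+O(q^{-3})$, and $f^q=f_0+O(q^{-2})$. Apply Theorem \ref{thm:kam} to $f^q$, with $\rho=u^2$, $I_1=[1,2]$ and a fixed $\mathcal D$. This gives maps $U_q\to\mathrm{id}$.

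For $w\in\mathcal D$, the circle $\Sigma=U_q(\T\times\{w\})$ is a graph over $\T$ on which $f^q$ is minimal. By exactness, $f(\Sigma)$ meets $\Sigma$. The intersection is closed and $f^q$-invariant, so $f(\Sigma)=\Sigma$. In the parameter given by $U_q$, the map $f|_\Sigma$ commutes with the irrational rotation by $w$, so it is a rotation. Comparing lifts shows that its angle is $w/q$. Therefore \eqref{eq:reflect} holds for
\[
X(\theta,\omega)=\Gamma\big(U_{q,1}(\theta,q\omega)\big),\qquad I=[1/q,2/q],\qquad \cC=\mathcal D/q,
\]
where $U_{q,1}$ is the first component of $U_q$. The set $\cC$ is again Diophantine.

Use $w=q\omega\in[1,2]$ as the parameter. Let $\kappa$ be the curvature and $\ell$ the length of $\partial\Omega$. As $q\to\infty$ we have $X\to\Gamma$, $\be\to\Gamma'/|\Gamma'|$, $r_+\to0$ and $\varrho\to\kappa|\Gamma'|$. Hence $Y\to\Gamma$, and $\be\cdot Y'>0$ for large $q$.

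The arc from $X(\theta)$ to $X(\theta+\omega)$ has length $t(\theta)$, where $qt\to w|\Gamma'|$ and $\int_0^1t\,d\theta=\ell\omega$. Taylor's formula gives, with smooth remainders,
\[
d=t-\frac{\kappa^2t^3}{24}+O(t^4),\qquad \be\cdot\frac{X'}{|X'|}=1-\frac{\kappa^2t^2}8+O(t^3).
\]
With $a=\frac1{24}\int_0^1\kappa^2|\Gamma'|^3\,d\theta>0$, it follows that
\[
q^2(\ell-L)\to3aw^2,\qquad q^3A\to2aw^3 .
\]
For the curve $(A,L)$ in the parameter $w$ we obtain
\[
q^3W\to-6a\ell w^2,\qquad q^5Z\to36a^2w^2,\qquad G\to-\frac4w,\qquad q^{-2}K\to-\frac{8\ell}{3aw^2}.
\]
So (N1) holds for large $q$. Moreover,
\[
\frac\ell a\left(\frac{q^3\Phi_1}2,\ \frac{q^3\Phi_2}2,\ \frac{q^2(\Phi_3-1)}3\right)\to\big(w^3,\ w_*^3,\ w^2-w_*^2\big).
\]
Suppose that $\deg P\le8$ and $P(w^3,w_*^3,w^2-w_*^2)=0$ on $[1,2]^2$. The identity then holds for all complex $w,w_*$. Multiplying $w$ and $w_*$ by cube roots of unity fixes the first two coordinates, and for generic $w,w_*$ it gives nine distinct values of the third. Thus $P$ vanishes on a generic line parallel to the third axis, and $P=0$. So the limit map has property (N2), and hence so does $\Phi$ for large $q$. We fix such a $q$.

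(ii) For the unit disk take $X=(\cos2\pi\theta,\sin2\pi\theta)$ and put $\vartheta=\pi\omega$. Then $\be\cdot Y'=2\pi\cos\vartheta>0$, and
\[
\gamma=\left(\frac{\sin\vartheta-\vartheta\cos\vartheta}\pi,\ \cos\vartheta\right),\qquad W=-\sin^2\vartheta,\qquad Z=\pi^2\sin^2\vartheta,\qquad K=-16\cot^2\vartheta .
\]
So (N1) holds on every compact interval $I\subset(0,1/2)$. Suppose that $P\circ\Phi=0$ on $I^2$, and fix $\omega\in I$. By analyticity the identity holds for all real $\omega_*$. Replacing $\omega_*$ by $\omega_*+2j$ with $j\in\Z$ fixes $\gamma_2$ and changes $\gamma_1$ by $-2j\gamma_2$. Hence the polynomial $P(\gamma_1(\omega)/\gamma_2(\omega),\cdot,\cdot)$ vanishes on infinitely many parallel lines, and is zero. Since $\gamma_1/\gamma_2$ is not constant, $P=0$. This proves (N2).

Since $4\int_0^{1/2}\sin^2(\pi\omega)\,d\omega=1$, we can choose $I$ and a Diophantine set $\cC$ with $\mu(\cC)>1-\eps$ for the disk. For a nearby domain, use normalized arclength and $u=\vartheta/\pi$ as coordinates. The billiard map is close to $f_0$ and is exact for $\rho=-\cos\pi u$. Theorem \ref{thm:kam} gives a map $X$ that satisfies \eqref{eq:reflect} on $\cC$ and is as $C^s$-close as we wish to the one for the disk. The conditions $\be\cdot Y'>0$, (N1), (N2) and $\mu(\cC)>1-\eps$ all persist.
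\end{proof}

\section{Properties of quasimodes}\label{sec:quasi}

Fix a caustic family, and a compact interval $I_0$ in the interior of $I$ that contains a neighborhood of $\cC$.

\subsection{Construction by stationary phase}

Define
\[
\Psi(x,\theta)=\be(\theta)\cdot(x-X(\theta))+S(\theta).
\]
Then $\Psi(x,\theta+1)=\Psi(x,\theta)+L$ and $\partial_\theta\Psi=\varrho\,\be^\perp\cdot(x-Y)$. So $\theta$ is a critical point exactly when $x$ lies on the line through $X(\theta)$ and $X(\theta+\omega)$. At a critical point,
\begin{equation}\label{eq:hess}
\partial_\theta^2\Psi=-\varrho^2\,\be\cdot(x-Y),\qquad\text{and}\qquad \partial_\theta^3\Psi=\varrho^2\,\be\cdot Y'>0\quad\text{if }x=Y(\theta).
\end{equation}

\begin{proposition}\label{prop:quasi}
There are a smooth complex function $b(\theta,\omega,h)$ on $\T\times I\times[0,1]$ and a smooth real function $\tilde\gamma_1(\omega,h)$, with $b(\theta,\omega,0)=1$ and $\tilde\gamma_1(\omega,0)=\gamma_1(\omega)$, such that the following holds. Put $\tilde\gamma=(\tilde\gamma_1,\gamma_2)$, and call $(k,\omega)$ \emph{admissible} if
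\[
k\,\tilde\gamma(\omega,1/k)\in\Z^2,\qquad \dist(\omega,\cC)\le k^{-1/2}.
\]
For admissible $(k,\omega)$, the function
\begin{equation}\label{eq:v}
v_{k,\omega}(x)=\sqrt{\frac k{2\pi}}\int_\T e^{ik\Psi(x,\theta)}\varrho(\theta)^{1/2}\,b(\theta,\omega,1/k)\,d\theta
\end{equation}
satisfies $(\Delta+k^2)v_{k,\omega}=0$ in $\R^2$ and $\norm{\mathcal Bv_{k,\omega}}_{L^\infty(\partial\Omega)}=O(k^{-\infty})$.
\end{proposition}

\begin{proof}
Write $v=v_{k,\omega}$ and $h=1/k$. Assume $kL\in2\pi\Z$ and $\dist(\omega,\cC)\le k^{-1/2}$. For any smooth $b$ the integrand is periodic, and $v$ solves the Helmholtz equation because it is a superposition of plane waves.

At $x=X(t)$ the critical points are $\theta=t$ and $\theta=t-\omega$. The critical values are $S(t)$ and $d(t-\omega)+S(t-\omega)$. By \eqref{eq:hess}, the second derivatives are $\varrho(t)r_+(t)$ and $-\varrho(t-\omega)r_-(t)$. The factor $|X'(t)|\,\be(\theta)\cdot\nu$ equals $-r_+(t)$ and $r_-(t)$ at these two points. Stationary phase \cite[Theorem 7.7.5]{Hormander} and Lemma \ref{lem:flat} give
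\begin{equation}\label{eq:boundary}
\begin{aligned}
v(X(t))&=e^{ikS(t)+i\pi/4}\,r_+(t)^{-1/2}\big(\alpha_+-ie^{ikA}\alpha_-\big)+O(k^{-\infty}),\\
\frac{|X'(t)|}{ik}\,\partial_\nu v(X(t))&=-e^{ikS(t)+i\pi/4}\,r_+(t)^{1/2}\big(\beta_++ie^{ikA}\beta_-\big)+O(k^{-\infty}).
\end{aligned}
\end{equation}
Here
\[
\alpha_+\sim\sum_{j\ge0}h^j(P_j^+b)(t),\qquad \alpha_-\sim\sum_{j\ge0}h^j(P_j^-b)(t-\omega),
\]
where $P_0^\pm=1$ and the $P_j^\pm$ are differential operators in $\theta$ with coefficients in $C^\infty(\T\times I)$. The amplitudes $\beta_\pm$ have expansions of the same form, with the same leading terms.

In the Dirichlet case we look for series $b\sim1+\sum_{j\ge1}h^jb_j(\theta,\omega)$ and $\psi\sim\sum_{j\ge1}h^j\psi_j(\omega)$ such that every coefficient of $\alpha_+-e^{i\psi}\alpha_-$ is flat. In the Neumann case we ask the same of $\beta_+-e^{i\psi}\beta_-$. The coefficient of $h^j$ has the form
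\[
b_j(t)-b_j(t-\omega)-i\psi_j-g_j(t),
\]
where $g_j\in C^\infty(\T\times I)$ is determined by the earlier terms. Choose $i\psi_j=-\int_\T g_j$. Define $b_j$ by its Fourier coefficients: $\hat b_j(0)=0$ and
\[
\hat b_j(l)=\frac{\chi\big(l^2|1-e^{-2\pi il\omega}|\big)}{1-e^{-2\pi il\omega}}\,\hat g_j(l),\qquad l\ne0 .
\]
Here $\chi$ is smooth, vanishes near $0$, and equals $1$ on $[c,\infty)$, where $c$ is the Diophantine constant of $\cC$. The multipliers and each of their $\omega$-derivatives grow at most polynomially in $l$, so $b_j$ is smooth. The cutoff equals $1$ for $\omega\in\cC$, so the coefficient of $h^j$ is flat. By Borel's lemma, we choose smooth functions $b$ and $\psi$ with these Taylor series at $h=0$.

Now set
\[
\tilde\gamma_1(\omega,h)=\frac1{2\pi}\Big(A(\omega)+h\big(\pm\tfrac\pi2-\operatorname{Re}\psi(\omega,h)\big)\Big),
\]
with the upper sign for Dirichlet and the lower sign for Neumann. For admissible pairs, $\pm ie^{ikA}=e^{i\operatorname{Re}\psi}$. The bracket in \eqref{eq:boundary} that corresponds to $\mathcal Bv$ is then
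\[
(1-e^{\operatorname{Im}\psi})(1+O(h))+O(k^{-\infty}),
\]
and the other bracket is $2+O(h)$. By Green's formula, $\int_{\partial\Omega}\bar v\,\partial_\nu v$ is real. Therefore
\[
0=\operatorname{Re}\int_0^1\bar v\,\frac{|X'|}{ik}\,\partial_\nu v\,dt=-(1-e^{\operatorname{Im}\psi})(2+O(h))+O(k^{-\infty}).
\]
Hence $1-e^{\operatorname{Im}\psi}=O(k^{-\infty})$, and so $\mathcal Bv=O(k^{-\infty})$.
\end{proof}

\subsection{The uniform \texorpdfstring{$L^p$}{Lp} estimates}

\begin{lemma}\label{lem:lp}
Let $1\le p\le\infty$. For admissible $(k,\omega)$ with $k$ large, $v=v_{k,\omega}$ and $|a_1|^2+|a_2|^2=1$,
\[
\norm{a_1v+a_2\bar v}_{L^p(\Omega)}\asymp\sigma_p(k^2).
\]
\end{lemma}

\begin{proof}
By compactness it suffices to work near a point $(x_0,\omega_0)\in\overline\Omega\times I_0$. If $x_0$ is not on the curve $Y(\cdot,\omega_0)$, all critical points are nondegenerate by \eqref{eq:hess}, and $v=O(1)$ nearby.

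Let $x_0=Y(\theta_0,\omega_0)$. The curve $Y$ is strictly convex, since its unit tangent $\be$ makes one monotone turn. So $\theta_0$ is the only critical point, and it is a fold by \eqref{eq:hess}. We apply \cite[Theorems 7.5.13 and 7.7.18]{Hormander}. Near $(\theta_0,x_0,\omega_0)$ we have
\[
\Psi=\tfrac13T^3+\zeta(x,\omega)T+\phi(x,\omega),
\]
where $T(\theta,x,\omega)$, $\zeta$ and $\phi$ are smooth and real, $\partial_\theta T\ne0$, and $T=\zeta=0$ at the base point. Moreover,
\begin{equation}\label{eq:airy}
v(x)=k^{1/6}g(x,\omega)\,e^{ik\phi}\Ai(k^{2/3}\zeta)+O(1),
\end{equation}
with $g$ smooth and nonzero. We have absorbed the term $O(k^{-1/6}|\Ai'(k^{2/3}\zeta)|)$ into the error, using $|\Ai'(s)|\le C(1+|s|)^{1/4}$.

At the base point, $\nabla_x\phi=\be$ and $\partial_\theta T\,\nabla_x\zeta=\varrho\,\be^\perp$. So $(\zeta,\phi)$ are coordinates near $x_0$, for all $\omega$ near $\omega_0$. Consider a box $B_\eta\subset\Omega$ on which $|\zeta|\le\eta$ and $\phi$ ranges over a fixed small interval. For fixed $\zeta$, the function
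\[
\phi\mapsto a_1ge^{ik\phi}+a_2\bar ge^{-ik\phi}
\]
is bounded. Its $L^2$ norm is $\asymp1$, because the cross term is $O(1/k)$ after integration by parts. Hence all its $L^p$ norms are $\asymp1$.

The main term of $a_1v+a_2\bar v$ therefore has $L^p(B_\eta)$ norm comparable to $k^{1/6}\norm{\Ai(k^{2/3}\,\cdot)}_{L^p(-\eta,\eta)}$. The function $\Ai(s)$ decays exponentially as $s\to+\infty$ and oscillates with amplitude $\asymp|s|^{-1/4}$ as $s\to-\infty$. So for fixed $\eta$ and large $k$ this norm is comparable to
\[
\eta^{1/p-1/4}\quad(p<4),\qquad (\log k)^{1/4}\quad(p=4),\qquad k^{\frac16-\frac2{3p}}\quad(p>4),
\]
with constants independent of $\eta$. The error in \eqref{eq:airy} contributes $O(\eta^{1/p})$. This proves the upper bound. It also proves the lower bound, once $\eta$ is fixed small enough.
\end{proof}

\section{Separation estimates for quasi-eigenvalues}

In this section $\gamma$ is any nondegenerate curve, and $I_0$ is a compact interval in the interior of $I$. The map $\tilde\gamma(\omega,h)=(\tilde\gamma_1(\omega,h),\gamma_2(\omega))$ is smooth and equals $\gamma$ at $h=0$. Let
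\[
\cQ(R)=\big\{(k,\omega)\in[R,2R]\times I_0:\ k\,\tilde\gamma(\omega,1/k)\in\Z^2\big\}.
\]
We call $(m,n)=k\,\tilde\gamma(\omega,1/k)$ the \emph{label} of $(k,\omega)$.

\begin{theorem}\label{thm:sep}
For every $\eps>0$ there is $N$ such that the number of pairs of distinct elements $(k,\omega),(k_*,\omega_*)\in\cQ(R)$ with $|k-k_*|\le R^{-N}$ is $O(R^{11/6+\eps})$.
\end{theorem}

We first set up the proof. By (N1), the map $Q(t,\omega)=t\gamma(\omega)$ is a diffeomorphism from $(0,\infty)\times\operatorname{int}I$ onto an open convex cone in the upper half-plane. Let $V$ be a compact convex subset of this cone whose interior contains $Q([1,2]\times I_0)$. The maps $Q_R(t,\omega)=t\tilde\gamma(\omega,1/(Rt))$ satisfy $Q_R=Q+O(1/R)$ on compact sets, with all derivatives. So for large $R$ they have inverses on $V$, and
\begin{equation}\label{eq:inverse}
Q_R^{-1}=Q^{-1}+O(1/R)\quad\text{in }C^\infty(V).
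\end{equation}
Let $F$ and $F_R$ be the first components of $Q^{-1}$ and $Q_R^{-1}$. An element of $\cQ(R)$ is determined by its label, and $k=RF_R(m/R,n/R)$.

Fix an integer $n\asymp R$. Let $\mathcal Z_n$ be the set of points $z=(m,m_*,n_*)\in\Z^3$ such that $(m,n)$ and $(m_*,n_*)$ are the labels of a pair counted in Theorem \ref{thm:sep}. We call $y=(\omega,\omega_*)$ the \emph{parameter} of $z$. Define
\[
\Phi_n(\omega,\omega_*)=\frac{\big(\tilde\gamma_1(\omega,h),\tilde\gamma_1(\omega_*,h),\gamma_2(\omega_*)\big)}{\gamma_2(\omega)},\qquad h=\frac{\gamma_2(\omega)}n .
\]
Then $\Phi_n\to\Phi$ in $C^\infty(I^2)$ as $n\to\infty$. We have $k=n/\gamma_2(\omega)$, and $k\mapsto k\tilde\gamma(\omega_*,1/k)$ has bounded derivative. Hence
\begin{equation}\label{eq:close}
|z-n\Phi_n(y)|\le CR^{-N}\qquad\text{for }z\in\mathcal Z_n .
\end{equation}
We shall show that a line contains $O(1)$ points of $\mathcal Z_n$, and that few lines are needed to cover $\mathcal Z_n$.

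\subsection{Points on a line}

\begin{lemma}\label{lem:line}
If $N\ge4$, every line in $\R^3$ contains $O(1)$ points of $\mathcal Z_n$.
\end{lemma}

\begin{proof}
For $\xi\in V$ and $v\in\R^2$, write
\begin{equation}\label{eq:fomega}
\xi+\tau v=f(\tau)\,\gamma(\omega(\tau)),\qquad f(\tau)=F(\xi+\tau v).
\end{equation}
In this proof primes denote $\tau$-derivatives. Let $\mathcal J(\xi,v)=(f,f',f'',f''')(0)$, and define $\mathcal J_R$ in the same way from $F_R$.

The curve $\gamma(\omega(\tau))$ is the image of $(1,\tau)/f$ under a linear map of determinant $\Theta=\det(\xi,v)$. Computing its two determinants gives $W\omega'=\Theta f^{-2}$ and $Z(\omega')^3=\Theta f''f^{-3}$. Consequently
\[
f^3f''=\Theta^2\,\frac Z{W^3},\qquad \frac{f''}f=\frac ZW\,(\omega')^2,
\]
first for $\Theta\ne0$ and then in general by continuity. In particular, $f''=0$ exactly when $v$ is parallel to $\xi$. If $v$ is not parallel to $\xi$, then
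\[
(\log|f^3f''|)'=G(\omega)\,\omega',\qquad K(\omega)=\frac f{f''}\big((\log|f^3f''|)'\big)^2 .
\]
By (N1), these identities express $\omega(0)$, and then $\omega'(0)$, as smooth functions of $\mathcal J(\xi,v)$. By \eqref{eq:fomega}, the same is true of $\xi$ and $v$. So $\mathcal J$ has a smooth left inverse on the set where $\det(\xi,v)\ne0$.

We claim that
\begin{equation}\label{eq:jet}
|\mathcal J(\xi,v)-\mathcal J(\xi_*,v_*)|\ge c\big(|\xi-\xi_*|+|v-v_*|\big)
\end{equation}
on the compact set where $\xi,\xi_*\in V$, $v$ is horizontal, and $|v|^2+|v_*|^2=1$. Suppose that the two jets agree at some point of this set. If $v=0$, then $v_*$ is parallel to $\xi_*$ and $\partial_{v_*}F(\xi_*)=0$. This forces $v_*=0$, which is impossible. So $v\neq0$, and $v$ is not parallel to $\xi$ because $\xi$ lies in the open upper half-plane. Then $f''\ne0$ for both jets, and the left inverse gives $(\xi,v)=(\xi_*,v_*)$. It also gives \eqref{eq:jet} near this point. Near any other point the left side of \eqref{eq:jet} is bounded below, so the claim follows by compactness. By \eqref{eq:inverse}, $\mathcal J_R-\mathcal J$ has Lipschitz constant $O(1/R)$. Hence \eqref{eq:jet} also holds for $\mathcal J_R$, with a smaller $c$.

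Now take a line through a point $(m,m_*,n_*)\in\mathcal Z_n$. Put $\xi=(m,n)/R$ and $\xi_*=(m_*,n_*)/R$. After scaling by $1/R$, the line corresponds to $\tau\mapsto(\xi+\tau v,\xi_*+\tau v_*)$, with $v$ horizontal and $|v|^2+|v_*|^2=1$. Both components lie in $V$ for $\tau$ in an interval of bounded length. On this interval set
\[
g(\tau)=F_R(\xi+\tau v)-F_R(\xi_*+\tau v_*),\qquad \rho=|\xi-\xi_*|+|v-v_*| .
\]
The two labels are distinct, so $\rho\ge1/R$. Since $|\xi-\xi_*+\tau(v-v_*)|+|v-v_*|\asymp\rho$, the claim and the smoothness of $F_R$ give
\[
\max_{0\le j\le3}|g^{(j)}(\tau)|\ge c\rho,\qquad \max_{0\le j\le4}|g^{(j)}(\tau)|\le C\rho .
\]
So the interval splits into $O(1)$ subintervals, on each of which $|g^{(j)}|\ge c'/R$ for one $j\le3$. Points of $\mathcal Z_n$ give values of $\tau$ that are $1/R$-separated and satisfy $|g(\tau)|\le R^{-N-1}$. If one subinterval contained $j+1$ of them, divided differences would give a point in it where $|g^{(j)}|\le CR^{2-N}$. This is impossible for $N\ge4$ and large $R$.
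\end{proof}

\subsection{The determinant estimate}

Divide $I_0^2$ into $O(R^{2\eps})$ squares of side at most $R^{-\eps}$. For each square $\square$, let $\mathcal Z_n(\square)$ be the set of points of $\mathcal Z_n$ whose parameter lies in $\square$.

\begin{lemma}\label{lem:det}
There are $d$ and $N_0$, depending only on $\eps$, such that for $N\ge N_0$ and large $R$ each set $\mathcal Z_n(\square)$ lies in the zero set of a nonzero polynomial $P\in\Z[z_1,z_2,z_3]$ of degree at most $d$.
\end{lemma}

\begin{proof}
Let $D=\binom{d+3}3$ and $s=\lfloor\sqrt D\rfloor-1$. Since $s$ grows like $d^{3/2}$, we can fix $d$ with $\eps s>2d$. Let $N_0=dD+1$. Take points $z^{(1)},\dots,z^{(D)}\in\mathcal Z_n(\square)$, with parameters $y^{(i)}$, and consider the integer
\[
\Delta_0=\det\big((z^{(i)})^\alpha\big)_{1\le i\le D,\ |\alpha|\le d}.
\]
On $\square$, each function $\Phi_n^\alpha$ differs by $O(R^{-\eps s})$ from its Taylor polynomial of degree less than $s$. Such polynomials in two variables form a space of dimension $s(s+1)/2\le D/2$. So the matrix $(\Phi_n(y^{(i)})^\alpha)$ differs by $O(R^{-\eps s})$ from a bounded matrix of rank at most $D/2$. Its determinant is therefore $O(R^{-\eps sD/2})$. By \eqref{eq:close},
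\[
|\Delta_0|\le CR^{dD}\big(R^{-\eps sD/2}+R^{-N}\big)<1 .
\]
Thus all these determinants vanish. The integer vectors $(z^\alpha)_{|\alpha|\le d}$ with $z\in\mathcal Z_n(\square)$ then span a proper subspace of $\Q^D$, which gives $P$.
\end{proof}

\subsection{The case of degree at most \texorpdfstring{$8$}{8}}

\begin{lemma}\label{lem:low}
Let $N\ge2J+2$, with $J$ as in (N2). For every nonzero real polynomial $P$ of degree at most $8$, the zeros of $P$ in $\mathcal Z_n(\square)$ lie on $O(R^{2/3})$ lines, uniformly in $P$.
\end{lemma}

\begin{proof}
Normalize $P$ so that the polynomial $P(n\,\cdot)$ has norm one, and let $g=P(n\Phi_n)$. Each derivative of $g$ is uniformly bounded. By (N2), $\max_{|\alpha|\le J}|\partial^\alpha g|\ge c$ everywhere. Let $T$ be the Taylor polynomial of $g$ at the center of $\square$. We take its degree, which depends only on $\eps$ and $J$, so large that $\norm{g-T}_{C^J(\square)}\le R^{-2J-2}$. In particular $T$ is not the constant $\pm R^{-2J-1}$.

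Let $y$ be the parameter of a zero of $P$ in $\mathcal Z_n(\square)$. By \eqref{eq:close}, $|T(y)|<R^{-2J-1}$. On the other hand, equivalence of norms on polynomials of fixed degree gives
\[
\sup_{|y'-y|\le R^{-2}}|T(y')|\ge c\max_{|\alpha|\le J}R^{-2|\alpha|}|\partial^\alpha T(y)|\ge c'R^{-2J}.
\]
So $y$ is within $R^{-2}$ of the real algebraic curve $T^2=R^{-4J-2}$, which has bounded degree.

The part of this curve in a fixed large disk is a union of $O(1)$ points and smooth convex arcs of bounded length and bounded total curvature. To see this, cut each irreducible component other than a line at its singular points, inflection points and vertical tangents, whose number is bounded by B\'ezout's theorem. Fix a small $\eta>0$, and cut the arcs into $O(\eta^{-1}R^{2/3})$ pieces whose length and total curvature are both at most $\eta R^{-2/3}$. The $R^{-2}$-neighborhood of each piece, or of each of the points, lies in a rectangle with sides $C\eta R^{-2/3}$ and $CR^{-4/3}$.

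Let $z^{(0)},z^{(1)},z^{(2)}\in\mathcal Z_n$ have parameters in one such rectangle. By \eqref{eq:close} and Taylor's formula for $\Phi_n$,
\[
z^{(i)}-z^{(0)}=t_i\mathbf a+O(R^{-1/3}),\qquad |t_i\mathbf a|\le C\eta R^{1/3},
\]
where $\mathbf a$ is the derivative of $\Phi_n$ at the parameter of $z^{(0)}$ in the direction of the long side. The integer vector $(z^{(1)}-z^{(0)})\times(z^{(2)}-z^{(0)})$ therefore has length at most $C\eta+O(R^{-2/3})$, with $C$ independent of $\eta$. For small $\eta$ it vanishes. So the points belonging to each rectangle are collinear.
\end{proof}

\subsection{The case of degree at least \texorpdfstring{$9$}{9}}

We need two results on integral points. Both are uniform in the coefficients. Let $B\ge3$.
\begin{enumerate}[label=(\alph*)]
\item (Salberger \cite[Sections 1--2]{Salberger}; see also \cite[Section 4]{CCDN}.) Let $P\in\Z[z_1,z_2,z_3]$ be absolutely irreducible of degree $d\ge2$. There is a polynomial over $\Q$ of degree $O_d(B^{1/\sqrt d}\log B)$, not divisible by $P$, which vanishes at all zeros of $P$ in $\Z^3\cap[-B,B]^3$.
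\item (Binyamini, Cluckers and Novikov \cite[Theorem 2]{BCN}; see also \cite{BCK}.) An irreducible curve of degree $e$ in $\mathbb A^3_\Q$ contains at most $Ce^2B^{1/e}(\log B)^C$ points of $\Z^3\cap[-B,B]^3$, where $C$ is absolute.
\end{enumerate}
The following consequence is standard; compare \cite[Theorem 7.2]{Salberger} and \cite[Section 2]{Verzobio}.

\begin{lemma}\label{lem:high}
Let $P\in\Z[z_1,z_2,z_3]$ be irreducible over $\Q$, of degree $d\ge9$. Its zeros in $\Z^3\cap[-B,B]^3$ lie on $O_{d,\eps}(B^{5/6+\eps})$ lines.
\end{lemma}

\begin{proof}
These zeros lie on a curve over $\Q$ of degree $O_d(B^{1/3}\log B)$. If $P$ is absolutely irreducible, this follows from (a) and B\'ezout's theorem. Otherwise each rational zero lies on all the conjugate components of the surface, so it is a singular point. It then lies on the curve $P=\partial_iP=0$, where $\partial_iP$ is a nonzero partial derivative.

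Let $e_1,e_2,\dots$ be the degrees of the irreducible components of this curve over $\Q$. At most $O_d(B^{1/3}\log B)$ of the components are lines. If $e_i\ge2$, then considering the cases $e_i\le\log B$ and $e_i>\log B$ gives
\[
e_i^2B^{1/e_i}\le B^{1/2}\log^2B+3e_i^2 .
\]
By (b), these components contain $O_{d,\eps}(B^{5/6+\eps})$ of the points in total. We take one line through each such point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Take $N\ge\max(4,N_0,2J+2)$. Factor the polynomial from Lemma \ref{lem:det} over $\Q$. Apply Lemma \ref{lem:low} to the factors of degree at most $8$, and Lemma \ref{lem:high} with $B=CR$ to the others. This covers $\mathcal Z_n(\square)$ by $O(R^{5/6+\eps})$ lines. By Lemma \ref{lem:line}, $\#\mathcal Z_n(\square)=O(R^{5/6+\eps})$. Summing over the $O(R^{2\eps})$ squares and the $O(R)$ values of $n$ gives $O(R^{11/6+3\eps})$ pairs. Since $\eps$ is arbitrary, the theorem follows.
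\end{proof}

\section{From quasimodes to eigenfunctions}

Fix a caustic family with nondegenerate action curve, and write $\mu=\mu(\cC)>0$. Let $\tilde\gamma$ be as in Proposition \ref{prop:quasi}, and let $N$ be given by Theorem \ref{thm:sep} with $\eps=1/12$.

\subsection{Spectral windows}

We call $(k,\omega)\in\cQ(R)$ \emph{isolated} if it is admissible and $|k-k_*|>R^{-N}$ for all other $(k_*,\omega_*)\in\cQ(R)$. Its \emph{window} is
\[
\cW=\big\{j:\ |k_j-k|\le\tfrac12R^{-N}\big\}.
\]
For fixed $R$, the windows of distinct isolated pairs are disjoint. By Weyl's law,
\begin{equation}\label{eq:weyl}
\sum_{\cW}\#\cW\le\#\{j:R-1\le k_j\le2R+1\}=(1+o(1))\,\cN_R,\qquad \cN_R=\frac{3|\Omega|}{4\pi}R^2 .
\end{equation}
We shall use the following consequence of Weyl's law without comment. If, for all large $R$, a set of indices contains at least $(\delta-o(1))\cN_R$ elements of these windows, then it has lower density at least $\delta$. This follows by summing over $R,R/2,R/4,\dots$.

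\begin{lemma}\label{lem:count}
For every compact $\cC'\subset\cC$, there are at least $(\frac12\mu(\cC')-o(1))\cN_R$ isolated pairs with $\dist(\omega,\cC')\le k^{-1/2}$.
\end{lemma}

\begin{proof}
For a large constant $C_0$, the set $\{t\gamma(\omega):R+C_0\le t\le2R-C_0,\ \omega\in\cC'\}$ has area
\[
\frac32R^2\int_{\cC'}|W|\,d\omega+O(R)=\frac12\mu(\cC')\cN_R+O(R).
\]
It is covered by the unit squares centered at the lattice points within distance $1$ of it. So the number of these lattice points is at least its area. By \eqref{eq:inverse}, each of them is the label of some $(k,\omega)\in\cQ(R)$ with $\dist(\omega,\cC')=O(1/R)$. By Theorem \ref{thm:sep}, all but $o(R^2)$ of these pairs are isolated.
\end{proof}

\begin{lemma}\label{lem:window}
Let $(k,\omega)$ be isolated, with window $\cW$, and let $v=v_{k,\omega}$. There is a linear map $\Xi:\mathbb C^2\to\operatorname{span}\{u_j:j\in\cW\}$ such that
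\[
\norm{\Xi a-a_1v-a_2\bar v}_{L^\infty(\Omega)}=O(R^{-\infty})|a|,\qquad \norm{\Xi a}_{L^p(\Omega)}\asymp\sigma_p(R^2)|a|
\]
for $a=(a_1,a_2)$ and $1\le p\le\infty$. In particular, $\#\cW\ge2$.
\end{lemma}

\begin{proof}
Let $|a|=1$ and $w=a_1v+a_2\bar v$. Let $H$ solve $(\Delta-1)H=0$ in $\Omega$ with $\mathcal BH=\mathcal Bw$. For either boundary condition, the maximum principle gives $\norm H_{L^\infty}\le C\norm{\mathcal Bw}_{L^\infty}$. This is $O(R^{-\infty})$ by Proposition \ref{prop:quasi}. The function $w-H$ satisfies the boundary condition, and
\[
(\Delta+k^2)(w-H)=-(1+k^2)H=O(R^{-\infty}).
\]
Let $\Xi a$ be the orthogonal projection of $w-H$ onto the span of the $u_j$ with $j\in\cW$, and put $r=w-H-\Xi a$. For $j\notin\cW$ we have $|\lambda_j-k^2|\ge\frac12R^{1-N}$. By the spectral theorem, $\norm r_{L^2}$ and $\norm{\Delta r}_{L^2}$ are $O(R^{-\infty})$. Elliptic regularity and the embedding $H^2(\Omega)\subset L^\infty(\Omega)$ give $\norm r_{L^\infty}=O(R^{-\infty})$. This proves the first estimate. The second follows from Lemma \ref{lem:lp}, and it shows that $\Xi$ is injective.
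\end{proof}

\subsection{The case of a general strictly convex domain}

Use the family from Proposition \ref{prop:exist}(i), and fix an integer $M\ge4/\mu$. Call a window \emph{small} if $\#\cW\le M$. By \eqref{eq:weyl}, at most $(\mu/4+o(1))\cN_R$ windows are not small. By Lemma \ref{lem:count}, there are at least $(\mu/4-o(1))\cN_R$ small windows. For each of them, Lemma \ref{lem:window} gives
\begin{equation}\label{eq:expand}
v_{k,\omega}=\sum_{j\in\cW}t_ju_j+O_{L^\infty}(R^{-\infty}),\qquad \sum_{j\in\cW}|t_j|^2\asymp1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By \eqref{eq:expand} and Lemma \ref{lem:lp}, every small window satisfies
\[
\sigma_p(R^2)\le C_p\sqrt M\,\max_{j\in\cW}\norm{u_j}_{L^p(\Omega)} .
\]
So it contains an index $j$ with $\norm{u_j}_{L^p}\ge c_p\sigma_p(\lambda_j)$. These indices have lower density at least $\mu/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scar}]
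For a small constant $c_0>0$, let $\mathcal S$ be the set of $j$ with the following two properties: $\lambda_j$ has multiplicity at most $M$, and $|\langle u_j,v_{k,\omega}\rangle|\ge c_0$ for some admissible $(k,\omega)$ with $|k-k_j|\le1$. By \eqref{eq:expand}, every small window meets $\mathcal S$ if $c_0$ is small enough. So $\mathcal S$ has lower density at least $\mu/4$, and (ii) holds.

Let $\mathfrak m$ be the semiclassical measure of a subsequence in $\mathcal S$. Write $v=v_{k,\omega}$ for the quasimode associated with $u_j$, and $h=1/k_j$. After passing to a further subsequence, $\omega\to\omega_\infty\in\cC$. The invariant torus of the caustic $Y(\cdot,\omega_\infty)$ is
\[
\mathcal T=\big\{(X(\theta)+t\be(\theta),\be(\theta)):\ \theta\in\T,\ 0\le t\le d(\theta)\big\},
\]
with all functions evaluated at $\omega_\infty$.

By Lemma \ref{lem:lp}, $v$ is bounded in $L^3(\Omega)$. So we can fix $\chi\in C_c^\infty(\Omega;[0,1])$ with $\norm{(1-\chi)v}_{L^2(\Omega)}\le c_0/2$ along the sequence. Let $a_0\in C_c^\infty(\R^4;[0,1])$ equal $1$ near $\mathcal T$, and put $a=\chi(x)a_0(x,\xi)$. Applying $\chi-a(x,hD)$ to \eqref{eq:v} multiplies the integrand by $\chi(x)(1-a_0(x,hk\be(\theta)))$. Since $hk\to1$ and $\omega\to\omega_\infty$, this factor eventually vanishes on a fixed neighborhood of the critical set of $\Psi$. Integration by parts in $\theta$ and pseudolocality give
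\[
\chi v=a(x,hD)(1_\Omega v)+o_{L^2}(1).
\]
Therefore
\[
\frac{c_0}2\le\limsup|\langle u_j,\chi v\rangle|\le C\limsup\norm{a(x,hD)^*u_j}_{L^2}=C\left(\int a^2\,d\mathfrak m\right)^{1/2},
\]
where $C$ does not depend on $a_0$. Letting $a_0$ decrease to the indicator function of $\mathcal T$ gives $\mathfrak m(\mathcal T)\ge c_0^2/(4C^2)$. This proves (i).

Finally, every set of density one contains infinitely many elements of $\mathcal S$, while each torus $\mathcal T$ has Liouville measure zero. So the eigenbasis is not quantum ergodic.
\end{proof}

\begin{remark*}
For almost every $\omega\in\cC$, the corresponding torus has positive mass for some semiclassical measure. To see this, let $M$ now be arbitrary. Let $\cC_M$ be the closed set of limits of $\omega$, as $R\to\infty$, along isolated pairs with $\#\cW\le M$. The proof above applies to every point of $\cC_M$. If $\cC'\subset\cC\setminus\cC_M$ is compact, then for large $R$ all the pairs in Lemma \ref{lem:count} have $\#\cW>M$. By \eqref{eq:weyl}, $\mu(\cC')\le2/M$. Hence $\bigcup_M\cC_M$ has full measure in $\cC$.
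\end{remark*}

\subsection{The case of a nearly circular domain}

\begin{proof}[Proof of Theorem \ref{thm:near}]
By Proposition \ref{prop:exist}(ii), we may assume $\mu\ge1-\eps/3$. Let $n_R$ be the number of windows, and $n_R'$ the number of windows with exactly two elements. Every window has at least two elements, so \eqref{eq:weyl} gives
\[
2n_R'+3(n_R-n_R')\le(1+o(1))\cN_R .
\]
By Lemma \ref{lem:count}, $n_R\ge(\mu/2-o(1))\cN_R$. Hence
\[
2n_R'\ge(3\mu-2-o(1))\cN_R\ge(1-\eps-o(1))\cN_R .
\]
Let $\mathcal S$ be the union, over all large $R$, of the windows with two elements. It has lower density at least $1-\eps$, and $\lambda_j$ has multiplicity at most two for $j\in\mathcal S$.

For a window with two elements, the map $\Xi$ of Lemma \ref{lem:window} is bijective. So each $u_j$ with $j$ in the window equals $\Xi a$ for some $a\in\mathbb C^2$. The case $p=2$ of that lemma gives $|a|\asymp1$. Its two estimates now give the approximation of $u_j$ by $a_1v+a_2\bar v$ and the two-sided $L^p$ bounds.
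\end{proof}

\end{document}
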